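\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Free actions on products of spheres at small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rank conjecture predicts that $r\le k$ whenever $(\Z/p)^r$ acts freely on a product of $k$ spheres. We prove it for products of odd-dimensional spheres when $p>2^b$, where $b$ is the number of spheres that do not have the smallest dimension. The number of spheres of smallest dimension, the dimensions themselves and the action on cohomology are arbitrary. A finer version shows that, for $n$ odd and $m>n$, the conjecture holds for $(S^n)^a\times(S^m)^b$ when $p\ge b+2$, hence for $(S^n)^a\times S^m$ at every odd prime. The general conjecture for odd primes is not settled here.
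\end{abstract}

\section*{Introduction}

A classical conjecture on transformation groups asserts that $(\Z/p)^r$ cannot act freely on a product of $k$ spheres unless $r\le k$. VandeBogert has recently proved it for $p=2$ \cite{VB}. For $p$ odd, it is known for two spheres \cite{Co,He}, for spheres of equal dimensions \cite{Ca,Br,AB}, for spheres whose dimensions are large compared with their differences \cite{OY}, and for primes larger than three times the dimension of the product \cite{Ha}.

This article does not prove the conjecture in full. It establishes it for new families in which the prime is fixed, the number of spheres is unbounded, and the dimensions are unequal and need not be close to each other. Let
$$X=(S^{d_1})^{k_1}\times\cdots\times(S^{d_s})^{k_s},\qquad d_1<\cdots<d_s,\quad s\ge 2,$$
with $d_1,\ldots,d_{s-1}$ odd. We show that the conjecture holds for $X$ as soon as
$$p>\prod_{l\ge 2}(k_l+1)\qquad\text{or}\qquad p>1+\sum_{l\ge 2}k_l\lfloor d_l/d_1\rfloor.$$
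Neither condition involves $k_1$, and the first does not involve the dimensions. For instance, the conjecture holds for $(S^n)^a\times S^m$ at every prime, for all $a$, all odd $n$ and all $m\ge n$.

\smallskip

The closest earlier work is that of Hanke \cite{Ha}, from which we take the idea of building a Sullivan model of the action in a range where the symmetric groups have no $p$-torsion. Hanke uses tame homotopy theory \cite{Dw}, in which this range is measured by the cohomological degree. We attach instead a separate filtration to each generator of the cohomology. The range is then measured by the number of times that one and the same generator can occur in a product, and this is why the spheres of smallest dimension impose no condition on $p$. Additional gradings and filtrations on algebras built from cells are a standard tool, developed systematically in \cite{GKRW}.

\medskip

The first section contains the homological algebra that we need. We describe the effect of killing a class in a commutative algebra with several filtrations: in low filtration, the result is a mapping cone.

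In the second section we assign weights to the generators of the cohomology of $X$. When $p$ is larger than an integer $\mu$ computed from these weights, we show that the complex of cochains of $X$ is obtained from the trivial module by taking $k$ times the cone of an endomorphism.

The third section deals with the rank conjecture. We remove the assumption that the group acts trivially in the lowest degree, prove the main theorem, and explain where the method stops.

\section{Filtered commutative algebras}

Throughout the article, $p$ is an odd prime, $\F=\F_p$, and the cohomology of spaces has coefficients in $\F$ unless otherwise specified. We use the language of stable symmetric monoidal $\infty$-categories \cite{Lu}. A commutative algebra is an $E_\infty$-algebra, $\Sym^j(V)=(V^{\otimes j})_{h\Sigma_j}$, and $\Sym(V)=\bigoplus_{j\ge0}\Sym^j(V)$ is the free commutative algebra on $V$.

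\subsection{Cones of endomorphisms}

Let $G$ be a finite group and let $\D=\Fun(BG,D(\F))$ be the derived category of $\F G$-modules, with the tensor product over $\F$. Given $M\in\D$, we write $\HH^i(M)$ for the cohomology of the underlying complex and $\HH^i(G,M)$ for the group of homotopy classes of maps $\F[-i]\to M$ in $\D$. If $\HH^i(M)=0$ for $i<n$, then
\begin{equation}\label{eq:lowest}
\HH^n(G,M)=\HH^n(M)^G.
\end{equation}

Assume that $\HH^*(M)$ is finite-dimensional and lies in non-negative degrees. The dimensions of the groups $\HH^i(G,M)$ grow at most polynomially, so that the series
$$P_M(t)=\sum_{i\ge0}\dim\HH^i(G,M)\,t^i$$
converges for $0\le t<1$.

\begin{lem}\label{le:cone}
Let $d\ge2$ and let $M'$ be the cone of a map $\varphi:M[-d]\to M$. For $0\le t<1$, we have $P_{M'}(t)\ge(1-t^d)P_M(t)$. If $\varphi=0$, then $P_{M'}(t)\ge P_M(t)$.
\end{lem}

\begin{proof}
The sequence $\HH^{i-d}(G,M)\to\HH^i(G,M)\to\HH^i(G,M')$ is exact, which gives the first inequality coefficient by coefficient. If $\varphi=0$, then $M$ is a direct summand of $M'$.
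\end{proof}

Given a $G$-space $X$, the complex of singular cochains $A=C^*(X;\F)$ is a commutative algebra in $\D$, and $\HH^*(G,A)$ is the cohomology $\HH^*_G(X)$ of the Borel construction.

\subsection{Several filtrations}

Fix $k\ge1$. We order $\N^k$ coordinatewise, and we denote by $\varepsilon_1,\ldots,\varepsilon_k$ its standard basis. Let $\C=\Fun(\N^k,\D)$. An object $S$ of $\C$ consists of complexes $S(u)$ with coherent transition maps $S(u)\to S(u')$ for $u\le u'$. We put $S(u)=0$ for $u\in\Z^k\smallsetminus\N^k$. Colimits in $\C$ are computed pointwise, and Day convolution makes $\C$ a symmetric monoidal category \cite[\S2.2.6]{Lu}.

Given $V\in\D$ and $w\in\N^k$, let $V\la w\ra$ be the object with value $V$ at every $u\ge w$ and value $0$ elsewhere. A map $V\la w\ra\to S$ is the same as a map $V\to S(w)$. The unit of $\C$ is $\mathbf 1=\F\la0\ra$, and we have
\begin{equation}\label{eq:day}
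(S\otimes V\la w\ra)(u)\simeq S(u-w)\otimes V,\qquad \Sym^j(V\la w\ra)\simeq\Sym^j(V)\la jw\ra.
\end{equation}
The functor $V\mapsto V\la0\ra$ is symmetric monoidal. In particular, $A\la0\ra$ is a commutative algebra in $\C$. A morphism of algebras $S\to A\la0\ra$ gives maps $\HH^*(S(u))\to\HH^*(X)$ that are compatible with the transition maps and with the products $S(u)\otimes S(u')\to S(u+u')$.

\subsection{Attaching a cell}

Let $S$ be a commutative algebra in $\C$, let $w\in\N^k$ and $n\ge1$, and let $e:\F[-n-1]\to S(w)$ be a map in $\D$. Put $E=\F[-n-1]\la w\ra$, so that $e$ is a map $E\to S$. We define
$$S'=S\otimes_{\Sym(E)}\mathbf 1\qquad\text{and}\qquad N=\mathrm{cone}(S\otimes E\longrightarrow S).$$
Here $\Sym(E)\to\mathbf 1$ is induced by the zero map, and $S\otimes E\to S$ is the $S$-linear extension of $e$.

The algebra $S'$ is a pushout of commutative algebras. Hence, extending a morphism of algebras $S\to B$ to $S'$ amounts to choosing a null-homotopy of $E\to S\to B$. Such a null-homotopy also defines an $S$-linear map $N\to B$. Taking $B=S'$, we get a canonical $S$-linear map $N\to S'$, through which all the maps $N\to B$ above factor.

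\begin{prop}\label{pr:cell}
Let $u\in\N^k$. Assume either that $n$ is odd and $u\not\ge pw$, or that $u\not\ge2w$. Then $N(u)\to S'(u)$ is an isomorphism. Consequently, there is a distinguished triangle
$$S(u-w)[-n-1]\xrightarrow{\ e\ }S(u)\longrightarrow S'(u)\rightsquigarrow.$$
\end{prop}

\begin{proof}
Consider one more filtration, indexed by $\N$, in which $S$ is placed in filtration $0$ and $E$ in filtration $1$. Forming the pushout that defines $S'$ in $\Fun(\N,\C)$, we obtain a sequence $F_0\to F_1\to\cdots$.

The colimit functor and the associated graded functor are symmetric monoidal and preserve colimits \cite[\S3.2]{Lu2}. So the colimit of the sequence is $S'$. The map $e$ becomes zero on associated graded objects, since its source lies in degree $1$ and its target in degree $0$. Therefore
$$F_j/F_{j-1}\simeq S\otimes\Sym^j(E[1]).$$
The filtered version of the map $N\to S'$ is an isomorphism on the graded pieces of degrees $0$ and $1$, whence $F_1\simeq N$.

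By (\ref{eq:day}), we have
$$(F_j/F_{j-1})(u)\simeq S(u-jw)\otimes\Sym^j(\F[-n]).$$
If $u\not\ge2w$, the first factor vanishes for all $j\ge2$. If $u\not\ge pw$, it vanishes for all $j\ge p$. Finally, let $n$ be odd and $2\le j<p$. The group $\Sigma_j$ has order prime to $p$, and it acts on $\F[-n]^{\otimes j}$ by the sign character, which is non-trivial. So the second factor vanishes. In both cases, we obtain $(F_j/F_{j-1})(u)=0$ for all $j\ge2$.
\end{proof}

\section{The complex of cochains}

\subsection{Weights}\label{se:weights}

Fix integers $1\le n_1\le\cdots\le n_k$. Given $J\subset\{1,\ldots,k\}$, put $n_J=\sum_{j\in J}n_j$. We define vectors $w_1,\ldots,w_k\in\N^k$ by induction:
\begin{equation}\label{eq:weights}
w_i=\varepsilon_i+\max\big\{w_J\ \big|\ n_J\le n_i\text{ and }n_j<n_i\text{ for all }j\in J\big\}.
\end{equation}
Here $w_J=\sum_{j\in J}w_j$, the empty set is allowed, and the maximum is taken coordinatewise. Let $v=w_1+\cdots+w_k$, and let
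$$\mu=\mu(n_1,\ldots,n_k)$$
be the largest coordinate of $v$.

We write $w_i(j)$ for the $j$-th coordinate of $w_i$. By induction, we have $w_i(i)=1$, and $w_i(j)=0$ whenever $j\ne i$ and $n_j\ge n_i$. In particular, $w_i=\varepsilon_i$ if $n_i=n_1$, and $v(i)=1$ if $n_i=n_k$.

Let $d_1<\cdots<d_s$ be the distinct values of the $n_i$, with multiplicities $k_1,\ldots,k_s$. Put $b=k_2+\cdots+k_s$.

\begin{lem}\label{le:mu}
We have
$$b+1\le\mu\le\prod_{l\ge2}(k_l+1)\le2^b\qquad\text{and}\qquad\mu\le1+\sum_{l\ge2}k_l\lfloor d_l/d_1\rfloor.$$
\end{lem}

\begin{proof}
If $n_i>n_1$, then $J=\{1\}$ occurs in (\ref{eq:weights}), so that $w_i(1)\ge1$. This gives $v(1)\ge b+1$.

Fix $j$ and let $t$ be such that $n_j=d_t$. Put $c_l=\sum_{n_i\le d_l}w_i(j)$. We have $c_t=1$. If $n_i=d_l$ with $l>t$, then $w_i(j)\le c_{l-1}$, hence $c_l\le(k_l+1)c_{l-1}$. We deduce that $v(j)=c_s\le\prod_{l>t}(k_l+1)$. Note also that $k_l+1\le2^{k_l}$.

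Finally, (\ref{eq:weights}) shows by induction on $i$ that $n_jw_i(j)\le n_i$. Therefore $v(j)\le1+\sum_{n_i>n_j}\lfloor n_i/n_j\rfloor$, which implies the last inequality.
\end{proof}

\subsection{Iterated cones}

Let $X$ be a $G$-space and let $A=C^*(X;\F)$. We assume that there are classes $y_i\in\HH^{n_i}(X)$, for $1\le i\le k$, with the following properties.
\begin{itemize}
\item[(H1)] The monomials $y_J=\prod_{j\in J}y_j$, for $J\subset\{1,\ldots,k\}$, form a basis of $\HH^*(X)$. The factors are written in increasing order.
\item[(H2)] Given $g\in G$, the class $gy_i-y_i$ is a linear combination of monomials $y_J$ with $|J|\ge2$.
\item[(H3)] The integer $n_i$ is odd whenever $n_i<n_k$.
\end{itemize}

The cone of the unit $\F\to A$ has no cohomology in degrees less than $n_1$, and $G$ acts trivially on $\HH^{n_1}(X)$ by (H2). Using (\ref{eq:lowest}), we can view the connecting homomorphism as a map
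$$\tau:\HH^{n_1}(X)\longrightarrow\HH^{n_1+1}(G,\F).$$
Up to sign, this is the transgression of the Borel fibration.

\begin{thm}\label{th:cones}
Assume $p>\mu$. There are objects $M_0\simeq\F$, $M_1,\ldots,M_k\simeq A$ of $\D$, with finite-dimensional cohomology in non-negative degrees, and distinguished triangles
$$M_{i-1}[-n_i-1]\xrightarrow{\ \varphi_i\ }M_{i-1}\longrightarrow M_i\rightsquigarrow\qquad(1\le i\le k).$$
Moreover, $\varphi_i=0$ if $n_i=n_1$ and $\tau(y_i)=0$.
\end{thm}

\begin{proof}
We construct by induction commutative algebras $S_0,\ldots,S_k$ in $\C$, together with morphisms of algebras $S_i\to A\la0\ra$, that satisfy the following condition.
\begin{itemize}
\item[$(*_i)$] For every $u\le v$, the map $\HH^*(S_i(u))\to\HH^*(X)$ is injective. Its image is spanned by the $y_J$ with $J\subset\{1,\ldots,i\}$ and $w_J\le u$.
\end{itemize}
We start with $S_0=\mathbf 1$. Let $i\ge1$, and put $S=S_{i-1}$, $n=n_i$ and $w=w_i$.

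\smallskip

We first choose the class to be killed. Let $T=S(w)$ and let $Q$ be the cone of $T\to A$. Since $w\le v$, condition $(*_{i-1})$ identifies $\HH^*(T)$ with a subspace of $\HH^*(X)$, and $\HH^*(Q)$ with the quotient.

Consider a monomial $y_J$ such that either $n_J<n$, or $n_J=n$ and $|J|\ge2$. Every $j\in J$ satisfies $n_j<n$, hence $j<i$. So $J$ occurs in (\ref{eq:weights}), we have $w_J\le w$, and $y_J\in\HH^*(T)$. It follows that $Q$ has no cohomology in degrees less than $n$. It also follows, by (H2), that the image of $y_i$ in $\HH^n(Q)$ is fixed by $G$. By (\ref{eq:lowest}), this image comes from a map $\F[-n]\to Q$ in $\D$.

Let $C=A\times_Q\F[-n]$. We have a distinguished triangle
$$\F[-n-1]\xrightarrow{\ e\ }T\longrightarrow C\longrightarrow\F[-n]$$
and a map $C\to A$ extending $T\to A$, that is, a null-homotopy of the image of $e$ in $A$. Since $y_i\notin\HH^*(T)$, the map $\HH^*(C)\to\HH^*(X)$ is injective with image $\HH^*(T)\oplus\F y_i$. Let $z\in\HH^n(C)$ be the class with image $y_i$. It maps to a generator of $\HH^n(\F[-n])$.

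Let $S_i=S'$ and $N$ be associated with $(S,w,e)$ as in \S1.3. The null-homotopy defines a morphism of algebras $S_i\to A\la0\ra$.

\smallskip

We claim that Proposition \ref{pr:cell} applies to every $u\le v$. Recall that $w(i)=1$. If $n$ is odd, then $u(i)\le\mu<p$, so that $u\not\ge pw$. If $n$ is even, then $n=n_k$ by (H3), hence $u(i)\le v(i)=1$ and $u\not\ge2w$. This proves the claim, and we have $N(u)\simeq S_i(u)$.

Let us check $(*_i)$. This condition only involves the underlying complexes, so we may forget the action of $G$. There is a canonical map $C\to N(w)$, and we denote again by $z$ the image of $z$ in $\HH^n(N(w))$. The unit and $z$ define an $S$-linear map
$$S\oplus\big(S\otimes\F[-n]\la w\ra\big)\longrightarrow N.$$
It is an isomorphism, because it induces isomorphisms on the first and last terms of the triangle $S\to N\to S\otimes\F[-n]\la w\ra$. Thus, for $u\le v$, we have
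$$\HH^*(S_i(u))=\HH^*(S(u))\oplus\HH^*(S(u-w))\cdot z.$$
The map $N\to A\la0\ra$ is $S$-linear and sends $z$ to $y_i$. By $(*_{i-1})$, it sends a basis of the right-hand side to the monomials $y_J$ with $w_J\le u$ and the monomials $y_Jy_i$ with $w_J+w\le u$, where $J\subset\{1,\ldots,i-1\}$. These are linearly independent by (H1). This proves $(*_i)$ and completes the induction.

\smallskip

Put $v_i=w_1+\cdots+w_i$ and $M_i=S_i(v_i)$. If $v_i\le u\le v$, then $\HH^*(S_i(u))$ is the span of all the monomials in $y_1,\ldots,y_i$. Therefore the transition map $M_i\to S_i(u)$ is an isomorphism in $\D$. In particular, we have $S_{i-1}(v_i)\simeq M_{i-1}$. We also have $M_0\simeq\F$ and $M_k\simeq A$. For $u=v_i$, the triangle of Proposition \ref{pr:cell} is
$$S_{i-1}(v_{i-1})[-n_i-1]\longrightarrow S_{i-1}(v_i)\longrightarrow S_i(v_i)\rightsquigarrow,$$
and it has the required form.

Assume finally that $n_i=n_1$. Then $w=\varepsilon_i$, and $1$ is the only monomial in $\HH^*(T)$. So the unit $\F\to T$ is an isomorphism, and $e=\pm\tau(y_i)$. The map $\varphi_i$ is induced by the multiplication by $e$, hence it vanishes if $\tau(y_i)=0$.
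\end{proof}

\begin{cor}\label{co:series}
Assume that $G=(\Z/p)^r$ and that $p>\mu$. Let $I$ be the set of indices $i$ such that $n_i=n_1$ and $\tau(y_i)=0$. For $0\le t<1$, we have
$$\sum_{j\ge0}\dim\HH^j_G(X)\,t^j\ \ge\ \frac{1}{(1-t)^r}\prod_{i\notin I}(1-t^{n_i+1}).$$
\end{cor}

\begin{proof}
We have $P_\F(t)=(1-t)^{-r}$. Apply Lemma \ref{le:cone} to each triangle of Theorem \ref{th:cones}.
\end{proof}

\begin{rmk}
Theorem \ref{th:cones} uses only the mod-$p$ cohomology of $X$, and makes no assumption on the Steenrod operations. It applies for example to actions on unitary groups and complex Stiefel manifolds that satisfy (H2).
\end{rmk}

\section{The rank conjecture}

\subsection{Previous results}

The conjecture is stated as follows in \cite{OY} for finite complexes. We allow finite-dimensional ones.

\begin{conj}\label{cj:rank}
If $(\Z/p)^r$ acts freely and cellularly on a finite-dimensional CW-complex homotopy equivalent to $S^{n_1}\times\cdots\times S^{n_k}$, then $r\le k$.
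\end{conj}

When the $n_i$ are equal and the action on cohomology is trivial, this is due to Carlsson \cite{Ca} and Browder \cite{Br}. Adem and Browder removed the assumption on the action for $p$ odd \cite{AB}. Hanke showed that $r$ is at most the number of odd $n_i$ when $p>3(n_1+\cdots+n_k)$ \cite[Theorem 1.3]{Ha}. VandeBogert proved the case $p=2$ for finite complexes. He also announced, as joint work with Walker, that the total mod-$p$ Betti number $\beta$ of a finite free simplicial $(\Z/p)^r$-set satisfies $\beta^{p-1}\ge p^r$ \cite{VB}. For a product of spheres this gives $r\le(p-1)k/\log_2p$, which is weaker than the conjecture for every odd $p$.

We shall use one result of Quillen \cite[Theorem 7.7]{Qu}, in the following form. Let $G$ be an elementary abelian $p$-group and let $X$ be a non-empty finite-dimensional $G$-CW-complex with $\HH^*(X)$ finite-dimensional. Then the Poincar\'e series of $\HH^*_G(X)$ is a rational function, and the order of its pole at $t=1$ is the largest rank of a subgroup of $G$ with a fixed point on $X$. For a free action, we only need the fact that this series is a polynomial.

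\subsection{The action in lowest degree}

The passage to a subgroup that acts trivially on cohomology follows the idea of Adem and Browder \cite{AB}. We include a proof of the estimate that we need.

\begin{lem}\label{le:lattice}
Let $L$ be a free abelian group of finite rank with a faithful action of $H=(\Z/p)^\rho$. There is an element $g\in H$ such that $g-1$ has rank at least $\rho$ on $L/pL$.
\end{lem}

\begin{proof}
We may assume $\rho\ge1$. The characters that occur in $L\otimes\mathbb{C}$ generate the dual of $H$, so they contain a basis $\chi_1,\ldots,\chi_\rho$ of it. Choose $g$ such that $\chi_i(g)\ne1$ for all $i$. The Galois conjugates $\chi_i^a$, for $1\le i\le\rho$ and $1\le a\le p-1$, are distinct and they all occur in $L\otimes\mathbb{C}$. Hence $L/L^g$ has rank at least $(p-1)\rho$.

Now $L/L^g$ is a torsion-free module over $\Z[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity acting as $g$. It is therefore projective of some rank $\rho'\ge\rho$. Its reduction modulo $p$ is free of rank $\rho'$ over $\Z[\zeta]/p\simeq\F[x]/(x^{p-1})$, where $x=g-1$. So $g-1$ has rank $(p-2)\rho'\ge\rho$ on this quotient of $L/pL$.
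\end{proof}

\subsection{The main theorem}

\begin{thm}\label{th:main}
Let $G=(\Z/p)^r$ and let $X$ be a finite-dimensional $G$-CW-complex with the integral cohomology ring of $S^{n_1}\times\cdots\times S^{n_k}$, where $n_1\le\cdots\le n_k$. Assume that $n_1$ is odd, as well as every $n_i$ with $n_i<n_k$.

If $p>\mu(n_1,\ldots,n_k)$, then a subgroup of $G$ of rank at least $r-k$ has a fixed point on $X$. In particular, $r\le k$ if the action is free.
\end{thm}

\begin{proof}
We keep the notation of \S\ref{se:weights}. Let $l\ge2$. The quotient of $\HH^{d_l}(X;\Z)$ by the decomposable classes is a free abelian group of rank $k_l$. By Lemma \ref{le:mu}, we have $k_l\le b\le\mu-1\le p-2$. An integral matrix of order $p$ has size at least $p-1$, so $G$ acts trivially on this quotient.

Let $L=\HH^{n_1}(X;\Z)$, so that $L/pL=\HH^{n_1}(X)$. Let $G_0$ be the kernel of the action of $G$ on $L$, and let $\rho$ be the rank of $G/G_0$. Consider the subspace
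$$K=\sum_{g\in G}(g-1)\HH^{n_1}(X).$$
Its dimension $c$ satisfies $c\ge\rho$ by Lemma \ref{le:lattice}.

Choose a basis $y_1,\ldots,y_{k_1}$ of $\HH^{n_1}(X)$ whose first $c$ elements span $K$. Complete it with the reductions modulo $p$ of the standard generators of higher degree. Since $n_1$ is odd, $\HH^{n_1}(X)$ generates an exterior algebra, and this choice of basis preserves (H1). The previous paragraphs show that (H2) holds for $G_0$, and (H3) holds by assumption.

Let $\tau:\HH^{n_1}(X)\to\HH^{n_1+1}(G_0,\F)$ be the transgression for $G_0$. Since $G$ is abelian, every $g\in G$ is an automorphism of the $G_0$-space $X$. The naturality of $\tau$ gives $\tau(gy)=\tau(y)$ for all $y$. Consequently, $\tau$ vanishes on $K$.

Corollary \ref{co:series}, applied to $G_0$, shows that the Poincar\'e series of $\HH^*_{G_0}(X)$ is bounded below on $[0,1)$ by
$$\frac{1}{(1-t)^{r-\rho}}\prod_{i>c}(1-t^{n_i+1}).$$
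Its pole at $t=1$ has therefore order at least $(r-\rho)-(k-c)\ge r-k$. The theorem follows from the result of Quillen recalled above.
\end{proof}

The last assertion holds as well for continuous free actions on the manifold $S^{n_1}\times\cdots\times S^{n_k}$. Indeed, the cell structure was used only to know that $\HH^*_{G_0}(X)$ is finite-dimensional, and in that case it is the cohomology of the closed manifold $X/G_0$.

Combining Theorem \ref{th:main} with Lemma \ref{le:mu}, we obtain the following cases of the conjecture.

\begin{cor}\label{co:cases}
Let $p$ be an odd prime and let $n$ be an odd positive integer. Conjecture \ref{cj:rank} holds in each case below, for every $a\ge1$ and with no assumption on the action on cohomology.
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|l}
\text{Product of spheres}&\text{Dimensions}&\text{Primes}\\\hline
(S^n)^a\times S^m& m\ge n&\text{all}\\
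(S^n)^a\times(S^m)^b& m\ge n& p\ge b+2\\
(S^n)^a\times S^{m_1}\times\cdots\times S^{m_b}& n<m_i<2n,\ m_i\text{ odd}& p\ge b+2\\
(S^n)^a\times S^{m_1}\times\cdots\times S^{m_b}& n<m_i,\ m_i\text{ odd}& p>2^b\\
(S^n)^a\times S^{m_1}\times\cdots\times S^{m_b}& n<m_i,\ m_i\text{ odd}& p>1+\sum_i\lfloor m_i/n\rfloor
\end{array}$$
\end{cor}

Together with \cite{VB}, the first line settles the conjecture at all primes for finite complexes homotopy equivalent to $(S^n)^a\times S^m$, with $n$ odd and $m\ge n$. The last line implies the conjecture for every product $X$ of odd-dimensional spheres when $p>\dim X/n_1$.

\begin{rmk}
Theorem \ref{th:main} does not contain Hanke's theorem, since we allow even-dimensional spheres only in the largest dimension, and we count them in the bound on $r$.

The condition on $p$ is needed in Proposition \ref{pr:cell}. The complex $\Sym^p(\F[-n])$ is non-zero, and its cohomology accounts for the Steenrod operations on a class of degree $n$. Once a coordinate of $v$ reaches $p$, these classes appear in $S_i(u)$, and the maps to $\HH^*(X)$ are no longer injective. Thus the argument does not cover $(S^n)^a\times(S^m)^b$, with $n<m$, when $b\ge p-1$.
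\end{rmk}

\begin{thebibliography}{99}

\bibitem{AB} A.~Adem and W.~Browder.
\newblock The free rank of symmetry of $(S^n)^k$.
\newblock {\em Invent. Math.}, 92:431--440, 1988.

\bibitem{Br} W.~Browder.
\newblock Cohomology and group actions.
\newblock {\em Invent. Math.}, 71:599--607, 1983.

\bibitem{Ca} G.~Carlsson.
\newblock On the rank of abelian groups acting freely on $(S^n)^k$.
\newblock {\em Invent. Math.}, 69:393--400, 1982.

\bibitem{Co} P.~E. Conner.
\newblock On the action of a finite group on $S^n\times S^n$.
\newblock {\em Ann. of Math. (2)}, 66:586--588, 1957.

\bibitem{Dw} W.~G. Dwyer.
\newblock Tame homotopy theory.
\newblock {\em Topology}, 18:321--338, 1979.

\bibitem{GKRW} S.~Galatius, A.~Kupers, and O.~Randal-Williams.
\newblock Cellular $E_k$-algebras.
\newblock arXiv:1805.07184.

\bibitem{Ha} B.~Hanke.
\newblock The stable free rank of symmetry of products of spheres.
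\newblock {\em Invent. Math.}, 178:265--298, 2009.

\bibitem{He} A.~Heller.
\newblock A note on spaces with operators.
\newblock {\em Illinois J. Math.}, 3:98--100, 1959.

\bibitem{Lu} J.~Lurie.
\newblock {\em Higher Algebra}.
\newblock Preprint, 2017.

\bibitem{Lu2} J.~Lurie.
\newblock Rotation invariance in algebraic $K$-theory.
\newblock Preprint, 2015.

\bibitem{OY} O.~B. Okutan and E.~Yal\c{c}{\i}n.
\newblock Free actions on products of spheres at high dimensions.
\newblock arXiv:1207.2363.

\bibitem{Qu} D.~Quillen.
\newblock The spectrum of an equivariant cohomology ring, I.
\newblock {\em Ann. of Math. (2)}, 94:549--572, 1971.

\bibitem{VB} K.~VandeBogert.
\newblock Carlsson's conjecture and the generalized total rank conjecture in characteristic two.
\newblock arXiv:2607.22844.

\end{thebibliography}

\end{document}
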